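\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Mat}{\operatorname{Mat}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\EE}{{\mathcal E}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\ZZ}{{\mathbb Z}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

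\title[Exotic holonomy in positive characteristic]{Exotic holonomy and non-liftable prime Fano varieties in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that Berger's classification of holonomy groups fails in every positive characteristic.
There are simply connected smooth projective varieties with trivial canonical bundle and strongly stable tangent bundle
which satisfy the Bochner principle for a group $\SL_r\otimes\SL_m$.
They are rigid and lift to no local ring in which $p\neq 0$.
The same construction gives non-liftable Fano varieties of Picard number one, of any index and in any positive characteristic.
\end{abstract}

\maketitle

\section{Introduction}

The symmetries of complex varieties with trivial canonical bundle are governed by two short lists.
The finite groups acting symplectically on K3 surfaces are the subgroups of eleven groups found by Mukai \cite{Mukai}.
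In any dimension $d$, the complexified holonomy group of a simply connected variety
with trivial canonical bundle and stable tangent bundle is $\SL_d$ or $\mathrm{Sp}_d$,
by the theorems of Berger and Yau (see \cite{Berger}, \cite{Beauville}).
In positive characteristic the first list becomes longer.
Building on \cite{DK}, Ohashi and Sch\"utt \cite{OS} determined it for tame actions and for the superspecial K3 surface,
and further wild cases are treated in \cite{WZ1}, \cite{WZ2}.
The largest group in \cite{OS} is $\mathrm{PSU}_4(3)$, acting on the Fermat quartic in characteristic $3$.
Only the group is new here, as every K3 surface lifts to characteristic zero \cite{Deligne}.

Our first main result says that in higher dimension the same unitary symmetry makes the second list longer as well.
Let $k$ be an algebraically closed field of characteristic $p>0$, and let $q>1$ be a power of $p$.
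We denote by
\[
X(q,r,n)\subset \mathrm{Gr}(r,n)
\]
the scheme of $r$-dimensional subspaces of $k^n$ on which the Fermat polynomial $x_1^{q+1}+\dots+x_n^{q+1}$ vanishes.
Thus $X(3,1,4)$ is the quartic above.
We write $\SL_r\otimes\SL_m$ for the image of $\SL_r\times\SL_m$ in $\SL_{rm}$.

\begin{theorem}[holonomy]
\label{thm:hol}
Let $q\geq 3$, $r\geq 2$ and $m=(q-1)r$.
Then $X=X(q,r,(q+1)r)$ is a simply connected smooth projective variety of dimension $rm$
with trivial canonical bundle, $\Pic X\cong\ZZ$ and strongly stable tangent bundle.

Its holonomy group is $H=\SL_r\otimes\SL_m$.
That is, the structure group of $T_X$ reduces to $H$, and
\[
H^0(X,\EE)=E^H
\]
for every representation $E$ of $H$ with associated vector bundle $\EE$.
\end{theorem}

The smallest example is the eightfold of lines on the Fermat quartic in $\PP^7$ in characteristic $3$,
with holonomy $\SL_2\otimes\SL_4$.
One might suspect that such a variety is merely a degenerate reduction of a complex variety with larger holonomy.
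Our second main result rules this out, whatever the sign of the canonical bundle.

\begin{theorem}[deformations]
\label{thm:def}
Let $r\geq 2$, $n\geq 3r+2$ and $(q,r)\neq(2,2)$.
Let $\mathcal X$ be a flat deformation of $X=X(q,r,n)$ over an Artin local ring $R$ with residue field $k$.
Then $p=0$ in $R$, and $\mathcal X\cong X\otimes_kR$.
In particular, $X$ lifts neither modulo $p^2$ nor to characteristic zero, even formally or after ramification.
\end{theorem}

The exception $(q,r)=(2,2)$ is necessary, since the variety of lines on a cubic deforms and lifts with the cubic.
For large $n$, we obtain the following consequence.

\begin{corollary}[Fano case]
\label{cor:Fano}
For any power $q\geq 3$ of $p$ and any $i\geq 1$, there is a smooth Fano variety over $k$
of Picard number one, index $i$ and dimension $4q-4+2i$ which lifts neither modulo $p^2$ nor to characteristic zero.
\end{corollary}

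Over $\CC$, suppose that the tangent bundle of a projective manifold is a tensor product of two bundles of rank at least two.
If the manifold is Fano, then it is a Grassmannian \cite{HM}.
If it is canonically polarized, then it is covered by a bounded symmetric domain \cite{KO}.
Both statements break down together with Berger's list:

\begin{corollary}[uniformization]
\label{cor:unif}
In every positive characteristic there are non-homogeneous Fano varieties,
and simply connected canonically polarized eightfolds,
which are smooth of Picard number one
and whose tangent bundle is a strongly stable tensor product of two bundles of rank at least two.
\end{corollary}

The varieties $X(q,r,n)$ themselves are not new.
Their smoothness, their tangent and canonical bundles and their relation with Deligne--Lusztig varieties
can be found in Cheng's work \cite{Cheng1}.
Cheng also showed that the surface of general type $X(q,2,5)$ does not lift for $q>2$ \cite{Cheng2}.
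Other Deligne--Lusztig varieties with trivial or negative canonical divisor are studied in \cite{GS}.
Non-liftable Calabi--Yau threefolds were constructed in \cite{Hirokado}, \cite{Schroer}, \cite{BCCO},
and a weak decomposition theorem in positive characteristic is proved in \cite{PZ}.
Non-liftable Fano varieties of higher Picard number arise from the failure of Kodaira vanishing \cite{Totaro}; compare also \cite{WW}.
We know of no earlier example with the properties of Theorem \ref{thm:hol},
nor of an earlier non-liftable smooth Fano variety of Picard number one.

There is no Ricci-flat metric at our disposal.
Instead we use that an open subset of $X$ is a finite \'etale cover of an affine space,
and prove that every global tensor has constant coefficients in the resulting coordinates.
For Theorem \ref{thm:def}, we show that a lift of $X$ would lift a certain representation of $\GL_r$.
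This idea goes back to Serre \cite{Serre}, who used finite groups;
we combine it with a depth argument of the kind used by Schlessinger \cite{Schlessinger}.

The holonomy group also determines differential forms and automorphisms.

\begin{theorem}
\label{thm:forms}
Let $X$ be as in Theorem \ref{thm:hol}.
\begin{enumerate}
\item We have $h^0(X,\Omega_X^m)=1$, and $h^0(X,\Omega_X^j)=0$ whenever $m\nmid j$.
\item The automorphism group of $X$ is the finite unitary group $\mathrm{PGU}_{(q+1)r}(q)$.
\end{enumerate}
\end{theorem}

Thus $X$ has no $2$-form, but it carries a form of degree $m$ with $2<m<\dim X$.

\begin{remark}
We do not classify the holonomy groups which occur in positive characteristic,
and we add nothing to the classification of groups acting on K3 surfaces.
The examples in Theorem \ref{thm:hol} and Corollary \ref{cor:Fano} have dimension at least $4(p-1)$.
We leave open what happens when $p$ is large compared with the dimension.
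\end{remark}

\subsection*{Notation and conventions}

Vectors are rows, and groups act on them from the right.
Representations are rational and finite-dimensional unless they are coordinate rings.

For a matrix $a$, we write $a^{(q)}$ for the matrix of $q$-th powers of the entries,
and $a^*$ for the transpose of $a^{(q)}$. Thus $(ab)^*=b^*a^*$.

Stability means slope stability.
A bundle is strongly stable if all its Frobenius pull-backs are stable.

\section{Holonomy and the Bochner principle}
\label{s:hol}

Let $X$ be a smooth projective variety of dimension $d$ and $H\subset\GL_d$ a connected reductive subgroup.
Suppose that the structure group of $T_X$ is reduced to $H$.
Then every representation $E$ of $H$ gives a vector bundle $\EE$, and there is an inclusion $E^H\subset H^0(X,\EE)$.
We say that $X$ has \emph{holonomy} $H$ if this inclusion is an equality for all $E$.

For a simply connected complex variety with trivial canonical bundle,
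the Bochner principle says that the complexified holonomy group of a Ricci-flat metric has this property \cite{Beauville}.
Algebraic holonomy groups of stable bundles were introduced by Balaji and Koll\'ar \cite{BK};
see \cite{BP} for positive characteristic.
We shall only need the definition just given and the following standard fact.

\begin{lemma}
\label{lem:intrinsic}
Let $H$ be a reductive subgroup of a reductive group $G$.
If $g\in G$ fixes $E^H$ pointwise for every representation $E$ of $G$, then $g\in H$.
\end{lemma}

\begin{proof}
The quotient $H\backslash G$ is affine \cite{Richardson}, so it embeds equivariantly into a representation of $G$.
The image of the base point is a vector with stabilizer $H$.
\end{proof}

Taking $G=\GL(T_xX)$, we see that the holonomy group is intrinsic.
It is the common stabilizer of the values at $x$ of all global sections of bundles associated with $T_X$.

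\section{Linear spaces on Fermat hypersurfaces}
\label{s:Fermat}

Put $V=k^n$ and $\beta(x,y)=xy^*$ for $x,y\in V$. The Fermat polynomial is $f(x)=\beta(x,x)$, and
\begin{equation}
\label{eq:expand}
f(t_1a_1+\dots+t_ra_r)=\sum_{i,j}t_it_j^q\,\beta(a_i,a_j).
\end{equation}
The monomials $t_it_j^q$ are distinct.
Hence $X=X(q,r,n)$ is defined by the $r^2$ equations $\beta(a_i,a_j)=0$ on a basis $a_1,\dots,a_r$ of the subspace.
From now on we put
\[
m=n-2r \qquad\text{and assume that}\qquad n\geq 3r+2,\ \text{ i.e.\ } m\geq r+2.
\]

\subsection{The tangent bundle}

Let $S\subset V\otimes\OO_X$ be the tautological bundle, with $\det S=\OO(-1)$,
and let $S^{(q)}$ be its pull-back by the $q$-th power Frobenius.
The form $\beta$ gives a surjection $V\otimes\OO_X\to (S^{(q)})^\vee$.
Its kernel $S'=\{x\mid\beta(x,S)=0\}$ contains $S$.
The quotient $B=S'/S$ has rank $m$, and there is a natural isomorphism
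\begin{equation}
\label{eq:det}
\det B\cong\det V\otimes(\det S)^{q-1}.
\end{equation}

\begin{lemma}[cf.\ \cite{Cheng1}]
\label{lem:tangent}
The scheme $X$ is smooth of dimension $rm$, with
\[
T_X\cong S^\vee\otimes B,\qquad \omega_X\cong\OO((q+1)r-n).
\]
\end{lemma}

\begin{proof}
The differential of the equations sends $(\dot a_i)$ to the matrix $(\beta(\dot a_i,a_j))$.
It is surjective when the $a_j$ are independent, and its kernel is given by $\dot a_i\in S'$.
This proves the first two claims. The last one follows from \eqref{eq:det}.
\end{proof}

\subsection{The cone of frames}

Let $Z\subset\Mat_{r\times n}=V^r$ be the affine cone defined by the equations $\beta(a_i,a_j)=0$,
and let $A$ be its graded coordinate ring.
The open subset $Z^\circ$ of matrices of rank $r$ is the frame bundle of $S$. In particular, it is smooth.

\begin{lemma}
\label{lem:cone}
The cone $Z$ is a normal irreducible complete intersection, and $Z\setminus Z^\circ$ has codimension at least $4$ in $Z$.
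Consequently
\[
H^0(Z^\circ,\OO)=A,\qquad H^1(Z^\circ,\OO)=H^2(Z^\circ,\OO)=0.
\]
\end{lemma}

\begin{proof}
By Lemma \ref{lem:tangent} for $X(q,j,n)$, the matrices of rank $j\leq r$ in $Z$ form a set of dimension $j(n-2j)+jr$.
For $j<r$ this falls short of $rn-r^2$ by
\[
(r-j)(n-r-2j)\geq n-3r+2\geq 4.
\]
So $Z$ is a complete intersection which is regular in codimension $3$.
It is therefore normal, and irreducible because a cone is connected.
As $Z$ is Cohen--Macaulay, it has depth at least $4$ along $Z\setminus Z^\circ$.
The last claims follow from the local cohomology sequence.
\end{proof}

\begin{proposition}
\label{prop:Pic}
The variety $X$ is irreducible and simply connected, and $\Pic X=\ZZ\cdot\OO(1)$.
\end{proposition}

\begin{proof}
Irreducibility follows from Lemma \ref{lem:cone}.
A complete intersection local ring which is regular in codimension $3$ is factorial \cite[XI, 3.14]{SGA2}.
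We apply this at the vertex of $Z$. Since $A$ is graded, it follows that $A$ is factorial, so $\Pic Z^\circ=0$.
The units of $A$ are constant. Hence the $\GL_r$-linearized line bundles on $Z^\circ$ are given by the characters of $\GL_r$,
and this computes $\Pic X$.

The projectivization $\PP(Z)$ is a complete intersection of dimension at least $2$, so it is simply connected \cite[XII, 3.5]{SGA2}.
By purity for complete intersections \cite[X, 3.4]{SGA2},
this remains true after removing a closed subset of codimension at least $3$.
Thus $\PP(Z^\circ)$ is simply connected.
It is a $\PGL_r$-torsor over $X$, so $X$ is simply connected, too.
\end{proof}

\subsection{Associated bundles}

We fix a generator of $\det V$.
By \eqref{eq:det}, the structure group of the pair $(S,B)$ reduces to the connected reductive group
\[
L=\{(g_1,g_2)\in\GL_r\times\GL_m\mid\det g_2=(\det g_1)^{q-1}\}.
\]
Every representation $E$ of $L$ thus gives a vector bundle $\EE$ on $X$.
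It is equivariant for the isometries of $\beta$ of determinant $1$.

The group $L$ is generated by $\SL_r\times\SL_m$ and the central cocharacter
\[
z(t)=(t^m,\;t^{(q-1)r}).
\]
We say that $E$ has \emph{weight} $w$ if $z(t)$ acts on it by $t^w$.
Since $\det S$ has weight $rm$, this implies
\begin{equation}
\label{eq:slope}
\frac{c_1(\EE)}{\operatorname{rk}\EE}=-\frac{w}{rm}\,c_1(\OO(1)).
\end{equation}

\section{Outline of the proofs of the main theorems}

Our results on holonomy and stability all come from the following form of the Bochner principle.
It holds for either sign of $\omega_X$ as well as for trivial $\omega_X$.

\begin{theorem}
\label{thm:Bochner}
Let $E$ be a representation of $L$ of weight $w\geq 0$. Then $H^0(X,\EE)=E^L$.
\end{theorem}

The remainder of the paper is arranged as follows.

\begin{enumerate}
\item[Section \ref{s:charts}]
writes an open subset of $X$ as an \'etale cover of the space of $r\times m$ matrices $u$.
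If a global section is given there by a polynomial of degree $d$,
then its leading term lies deep in a filtration of $E$ which moves with $u$ (Proposition \ref{prop:pole}).

\item[Section \ref{s:Bochner}]
shows that this filtration moves too fast for a polynomial of degree $d>0$ to follow it (Lemma \ref{lem:degree}).
This leads to Theorem \ref{thm:Bochner}.

\item[Section \ref{s:def}]
shows that every deformation of $X$ comes from a $\GL_r$-equivariant deformation of the cone $Z$,
and determines the equations of the latter.

\item[Section \ref{s:proofs}]
deduces the statements of the introduction.
\end{enumerate}

\section{Flat coordinates}
\label{s:charts}

\subsection{Two charts}

By the Lang--Steinberg theorem, the map $g\mapsto gg^*$ is surjective on $\GL_n$.
We may therefore choose coordinates on $V=k^r\oplus k^m\oplus k^r$ such that
\[
\beta(x,y)=x_1y_3^*+x_3y_1^*-x_2y_2^*.
\]
Let $X_1\subset X$ be the open set of row spaces of matrices $(1,u,v)$,
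where $u\in M:=\Mat_{r\times m}$ and $v\in\Mat_{r\times r}$. It is given by
\begin{equation}
\label{eq:chart}
v+v^*=uu^*.
\end{equation}
Hence $u\colon X_1\to M$ is a finite \'etale Galois cover with group
\[
\Gamma=\{c\in\Mat_{r\times r}(k)\mid c+c^*=0\}.
\]
This group acts on all of $X$, through the unipotent isometries $(x_1,x_2,x_3)\mapsto(x_1,x_2,x_3+x_1c)$.

On $X_1$, the rows of the matrices
\[
\mathbf s=(1,u,v),\qquad \mathbf b=(0,1,u^*)
\]
are $\Gamma$-invariant frames of $S$ and $B$.
Together with the rows of $(0,0,1)$ they form a basis of $V$ of determinant $1$,
and $\beta((0,0,1),\mathbf s)$ is the identity matrix.
So $(\mathbf s,\mathbf b)$ is an $L$-frame for a suitable choice of the generator of $\det V$.
We use it to write sections of $\EE$ over $X_1$ as functions $\varphi\colon X_1\to E$.

Let $J=\diag((-1)^r,1,\dots,1)\in\GL_m$.
The isometry $\iota(x_1,x_2,x_3)=(x_3,x_2J,x_1)$ has determinant $1$.
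It carries $X_1$ to the chart $X_2$ of row spaces of matrices $(v',u',1)$, and our frame to the $L$-frame
\[
\mathbf s'=(v',u',1),\qquad \mathbf b'=J\,(u'^*,1,0).
\]

\begin{lemma}
\label{lem:transition}
On $X_1\cap X_2$, a section with coordinate $\varphi$ in the first frame has coordinate $\varphi\cdot g$ in the second, where
\[
g=(v,NJ),\qquad N=1-u^*v^{-1}u.
\]
\end{lemma}

\begin{proof}
Clearly $\mathbf s=v\,\mathbf s'$, so $v'=v^{-1}$ and $u'=v^{-1}u$. Modulo $S$ we have
\[
\mathbf b\equiv\mathbf b-u^*v^{-1}\mathbf s=(-u^*v^{-1},\,N,\,0).
\]
A vector of $S'$ whose third component vanishes is a combination of the rows of $\mathbf b'$.
Comparing middle components gives $\mathbf b\equiv NJ\,\mathbf b'$.
\end{proof}

\subsection{The transition function at infinity}

Minus the degree is a valuation of $k(M)$.
We fix an extension to $k(X)$ and denote its negative again by $\deg\colon k(X)^\times\to\QQ$.
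Let $\mathfrak o=\{\deg\leq 0\}$ be the valuation ring.
The degree of a vector or a matrix is the largest degree of an entry.

Write $u=u_{11}u_0$. Then $u_0$ has entries in $\mathfrak o$, and its reduction is the generic point of $\PP(M)$.
Since $\det(uu^*)$ is a non-zero homogeneous polynomial, we have $u_0u_0^*\in\GL_r(\mathfrak o)$. Therefore
\[
\mathfrak o^m=P\oplus P',\qquad P=\mathfrak o^r\,u_0,\qquad P'=\{b\in\mathfrak o^m\mid bu^*=0\}.
\]
Choose $h\in\SL_m(\mathfrak o)\subset L(\mathfrak o)$ whose first $r$ rows span $P$ and whose last $m-r$ rows span $P'$.
We also introduce the cocharacter of $L$ given by
\[
\gamma(t)=\bigl(t\cdot 1_r,\;\diag(t^{q-1}\cdot 1_r,\;1_{m-r})\bigr).
\]

\begin{lemma}
\label{lem:infinity}
The centre of the valuation lies in $X_2$. Moreover
\[
g=h^{-1}\,\gamma(\eta)\,h\,g_0
\]
for some $g_0\in L(\mathfrak o)$ and some $\eta\in k(X)$ of degree $(q+1)/q$.
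\end{lemma}

\begin{proof}
The right hand side of \eqref{eq:chart} has degree $q+1$.
Hence $\deg v>0$, so the term $v^*$ dominates on the left and $\deg v=(q+1)/q$.
Let $\eta$ be an entry of $v$ of this degree and write $v=\eta v_0$.
By \eqref{eq:chart}, the reductions of $v_0^*$ and $u_0u_0^*$ agree up to a non-zero factor.
Thus $v_0\in\GL_r(\mathfrak o)$.
It follows that $v'=v^{-1}$ and $u'=v^{-1}u$ have negative degree, which proves the first claim.

The matrix $N$ acts as the identity on $P'$. On the span of $P$ we compute
\[
uN=(1-uu^*v^{-1})\,u=-v^*v^{-1}u=\eta^{q-1}\,(-v_0^*v_0^{-1})\,u.
\]
So $N$ acts there as $\eta^{q-1}$ times an automorphism of the lattice $P$. In other words,
\[
N=h^{-1}\diag(\eta^{q-1}\cdot 1_r,\,1_{m-r})\,h\,N_0\qquad\text{with } N_0\in\GL_m(\mathfrak o).
\]
We take $g_0=(v_0,N_0J)$. It lies in $L$ because $g$, $h$ and $\gamma(\eta)$ do.
\end{proof}

\subsection{A moving filtration}

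Let $E$ be a representation of $L$.
Write $E=\bigoplus_j E_j$, where $\gamma(t)$ acts on $E_j$ by $t^j$.
For a real number $c$, put $E_{\leq -c}=\bigoplus_{j\leq -c}E_j$.

Let $Q\subset\SL_m$ be the parabolic subgroup which stabilizes the span of the last $m-r$ basis vectors.
Its Levi factor commutes with $\gamma$, and its unipotent radical lowers the weights of $\gamma$.
Hence $Q$ preserves $E_{\leq -c}$.
For $u\in M$ of rank $r$, we can thus define a subspace
\[
E(u,c)=E_{\leq -c}\cdot a\;\subset\;E,
\]
where $a\in\SL_m$ is any matrix whose last $m-r$ rows span $\{b\mid bu^*=0\}$.
These subspaces form a subbundle of the trivial bundle over the set of matrices of rank $r$.

\begin{proposition}
\label{prop:pole}
Suppose that a global section of $\EE$ is given on $X_1$ by a polynomial $\varphi(u)$ of degree $d\geq 0$.
Then its homogeneous part $\Phi$ of degree $d$ satisfies
\[
\Phi(u)\in E\Bigl(u,\frac{dq}{q+1}\Bigr)\qquad\text{for all $u\in M$ of rank $r$.}
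\]
\end{proposition}

\begin{proof}
The section is regular at the centre of the valuation.
By Lemmas \ref{lem:transition} and \ref{lem:infinity}, this gives $\varphi\cdot h^{-1}\gamma(\eta)\in E\otimes\mathfrak o$.
So the component of $\varphi\cdot h^{-1}$ in $E_j$ has degree at most $-j(q+1)/q$.
This is less than $d$ whenever $j>-dq/(q+1)$.
Hence the reduction of $u_{11}^{-d}\,\varphi\cdot h^{-1}$ has non-zero components only for $j\leq -dq/(q+1)$.
By the choice of $h$, this is the claim at the generic point of $\PP(M)$.
The condition is closed, so it holds for all $u$ of rank $r$.
\end{proof}

\section{Global tensors}
\label{s:Bochner}

\subsection{Degree criterion}

The next lemma gives an estimate in the opposite direction to Proposition \ref{prop:pole}.

\begin{lemma}
\label{lem:degree}
Let $E$ have weight $0$. Let $\Phi\colon M\to E$ be a non-zero homogeneous polynomial map of degree $d$
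such that $\Phi(u)\in E(u,c)$ for all $u$ of rank $r$. Then
\[
c\;\leq\; d\cdot\frac{q-1}{q}\cdot\frac{m-r}{m}.
\]
\end{lemma}

\begin{proof}
Let $a\in\SL_m$ act on $M$ by $u\mapsto u\,{}^ta^{-1}$, and on $E$ through $a^{(q)}$.
The first action replaces $\{b\mid bu^*=0\}$ by its image under $a^{(q)}$.
So the family of subspaces $E(u,c)$ is equivariant,
and the maps $\Phi$ as in the lemma form, together with $0$, a non-zero representation $W$ of $\SL_m$.

Let $M_0\subset M$ consist of the matrices whose last $m-r$ columns vanish.
This subspace is stable under $Q$, and its translates under $\SL_m$ cover $M$.
Restriction to $M_0$ is therefore a non-zero $Q$-equivariant map
\[
\mathrm{res}\colon W\longrightarrow \Sym^d(M_0^\vee)\otimes E_{\leq -c}.
\]

Consider the cocharacter $\lambda(t)=\diag(t^{m-r}\cdot 1_r,\;t^{-r}\cdot 1_{m-r})$ of $\SL_m$. In $L$ we have
\begin{equation}
\label{eq:cochar}
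\gamma(t)^m=z(t)\,\lambda(t)^{q-1}.
\end{equation}
As $z$ acts trivially, $\lambda$ has weight $mj/(q-1)$ on $E_j$ for the original action,
and $q$ times this weight for the action through $a^{(q)}$.
On $M_0^\vee$ it has weight $m-r$.
So all weights of $\lambda$ on the target of $\mathrm{res}$ are at most
\[
d(m-r)-\frac{qmc}{q-1}.
\]

Suppose that this number is negative.
Then the image of the dual of $\mathrm{res}$ is a non-zero $Q$-submodule of $W^\vee$ on which $\lambda$ has only positive weights.
It contains an eigenvector for a Borel subgroup of $Q$ containing the diagonal torus.
The weight of such a vector in a representation of $\SL_m$ is dominant.
But $\lambda$ is antidominant for this Borel subgroup, so it has weight $\leq 0$ on the eigenvector.
This contradiction proves the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{thm:Bochner}}

We first assume that $w=0$. Let $\sigma\in H^0(X,\EE)$ have coordinate $\varphi\colon X_1\to E$.

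\subsubsection{The function $\varphi$ is constant}
\label{sss:constant}

Form the product
\[
\psi=\prod_{c\in\Gamma}(1,\varphi\circ c)\colon\; X_1\longrightarrow\Sym^{|\Gamma|}(k\oplus E).
\]
Each $\varphi\circ c$ is the coordinate of a translate of $\sigma$.
Hence $\psi$ is the coordinate of a non-zero global section of a bundle of weight $0$.
It is $\Gamma$-invariant, so it is a polynomial in $u$, say of degree $d$.
Proposition \ref{prop:pole} and Lemma \ref{lem:degree} together give
\[
d\cdot\frac{q}{q+1}\;\leq\; d\cdot\frac{q-1}{q}\cdot\frac{m-r}{m}.
\]
Since $q/(q+1)>(q-1)/q$, this forces $d=0$.
Thus $(1,\varphi(x))$ is, for every $x\in X_1$, a linear factor of one fixed non-zero element of the polynomial ring $\Sym(k\oplus E)$.
So $\varphi$ takes finitely many values. As $X_1$ is irreducible, $\varphi$ is constant.

\subsubsection{Invariance under $\SL_m$}

We now apply Proposition \ref{prop:pole} to $\varphi$ itself, with $d=0$.
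Every subspace of $k^m$ of dimension $m-r$ has the form $\{b\mid bu^*=0\}$.
It follows that the $\SL_m$-submodule $E'$ generated by $\varphi$ is contained in $E_{\leq 0}$.
By \eqref{eq:cochar}, the weights of $\lambda$ on $E'$ are then non-positive.
They sum to zero because $\SL_m$ has no non-trivial characters.
So the non-central torus $\lambda(\mathbb G_m)$ acts trivially on $E'$, and hence so does $\SL_m$.

\subsubsection{Invariance under $L$}

The group $L$ acts on $E^{\SL_m}$ through $L/\SL_m=\GL_r$.
By Lemma \ref{lem:transition}, the coordinate of $\sigma$ on $X_2$ is therefore $\varphi\cdot v$.
It is constant, by \ref{sss:constant} applied to the translate of $\sigma$ under $\iota$.
On the other hand, the map $u\mapsto uu^*$ has surjective differential at matrices of rank $r$.
By \eqref{eq:chart}, the map $v\colon X_1\to\Mat_{r\times r}$ is thus dominant.
So $\varphi$ is fixed by $\GL_r$, and $\varphi\in E^L$.

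\subsubsection{Positive weight}

Finally let $w>0$, so that $E^L=0$.
Choose a non-zero section $\tau$ of $\OO(w)$.
Then $\sigma^{\otimes rm}\otimes\tau$ is a section of a bundle of weight $0$.
By what we have proved, it is either zero or nowhere vanishing.
It vanishes along the divisor of $\tau$, so $\sigma=0$.
This completes the proof of Theorem \ref{thm:Bochner}.
\qed

\subsection{Stability}

\begin{corollary}
\label{cor:stable}
If $E$ is an irreducible representation of $L$, then $\EE$ is strongly stable.
In particular, $T_X$ is strongly stable.
\end{corollary}

\begin{proof}
Frobenius pull-backs of $\EE$ are associated with Frobenius twists of $E$, which are again irreducible.
So it suffices to prove stability.

Let $\mathcal F\subset\EE$ be a subsheaf of rank $j$, with $0<j<\operatorname{rk}\EE$, whose slope is at least that of $\EE$.
By Proposition \ref{prop:Pic} we have $\det\mathcal F=\OO(a)$ for some $a\in\ZZ$.
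This gives a non-zero section of $\Lambda^j\EE\otimes(\det S)^a$ which is decomposable at the generic point.
That bundle has slope $\leq 0$, hence weight $\geq 0$ by \eqref{eq:slope}.
By Theorem \ref{thm:Bochner}, the section comes from a decomposable vector of $\Lambda^jE$ spanning an $L$-stable line.
This vector defines a subrepresentation of $E$ of dimension $j$, a contradiction.
\end{proof}

\section{Deformations}
\label{s:def}

We return to the coordinates of Section \ref{s:Fermat}.
Throughout this section, $R$ is an Artin local ring with residue field $k$, and $\mathcal X$ is a flat deformation of $X$ over $R$.

\subsection{Deforming the cone}

Let $R[a]=R[a_1,\dots,a_r]$ be the coordinate ring of $\Mat_{r\times n}$ over $R$.
The diagonal torus of $\GL_r$ grades it by the multidegree $\alpha\in\ZZ^r$ in the rows $a_1,\dots,a_r$.
We call $\alpha$ \emph{admissible} if $\alpha=e_i+qe_j$ for some $i,j$.
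These are the multidegrees of the equations $\beta(a_i,a_j)$.

\begin{proposition}
\label{prop:cone}
There is a $\GL_r$-stable ideal $I\subset R[a]$ such that $R[a]/I$ is a flat deformation of $A$,
and $\mathcal X$ is the quotient by $\GL_r$ of the locus of rank $r$ in $\operatorname{Spec}R[a]/I$.
\end{proposition}

\begin{proof}
Let $U$ be the standard representation of $\GL_r$ or its dual.
It is both a Weyl module and a dual Weyl module, so
\begin{equation}
\label{eq:Ext}
\Ext^i_{\GL_r}(U,U)=0\qquad (i>0)
\end{equation}
by \cite[II.4.13]{Jantzen}.
The spectral sequence of the torsor $Z^\circ\to X$ and Lemma \ref{lem:cone} give
\[
H^2(X,\End S)=H^2(\GL_r,\End U\otimes A).
\]
Only the part on which the centre of $\GL_r$ acts trivially contributes to the right hand side.
This part is $\End U\otimes A_0=\End U$, so the group vanishes by \eqref{eq:Ext}.
Hence $S$ extends to a vector bundle on $\mathcal X$.

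Let $\mathcal Z^\circ$ be its frame bundle and $A_R=H^0(\mathcal Z^\circ,\OO)$.
Since $H^1(Z^\circ,\OO)=0$, the functor $D\mapsto H^0(\mathcal Z^\circ,\OO\otimes_RD)$ is exact on finite $R$-modules.
So $A_R$ is flat over $R$, and $A_R\otimes_Rk=A$.
The map $\mathcal Z^\circ\to\operatorname{Spec}A_R$ is an open immersion, because it is one over $k$ and both schemes are flat.

The group $\GL_r$ acts on $A_R$, and its centre defines a grading.
The part of degree one is a deformation of the representation $A_1=U^{\oplus n}$. It is trivial by \eqref{eq:Ext}.
We obtain an equivariant map $R[a]\to A_R$ lifting $k[a]\to A$.
It is surjective by Nakayama's lemma, and we let $I$ be its kernel.
\end{proof}

By flatness, the part of $I$ of multidegree $\alpha$, where $|\alpha|=q+1$,
is free of rank one if $\alpha$ is admissible, and is zero otherwise.
For $\alpha=(q+1)e_1$ it is generated by a form $f_R(a_1)$ lifting the Fermat polynomial $f(a_1)$.
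We expand
\[
f_R(t_1a_1+\dots+t_ra_r)=\sum_{|\alpha|=q+1}F_\alpha(a)\,t^\alpha.
\]
The polynomial $F_\alpha$ has multidegree $\alpha$, and it lies in $I$ because $I$ is $\GL_r$-stable. Therefore
\begin{equation}
\label{eq:vanish}
F_\alpha=0\qquad\text{unless $\alpha$ is admissible.}
\end{equation}

\subsection{The obstruction}

From now on we assume that $r\geq 2$ and $(q,r)\neq(2,2)$.

\begin{lemma}
\label{lem:p=0}
We have $p=0$ in $R$.
\end{lemma}

\begin{proof}
Substituting $a_1=\dots=a_r=x$ in $F_\alpha$ gives $\binom{q+1}{\alpha}f_R(x)$, and $f_R$ has a unit among its coefficients.
By \eqref{eq:vanish}, the multinomial coefficient $\binom{q+1}{\alpha}$ is thus zero in $R$ for every non-admissible $\alpha$.
The following table gives, in each case, a non-admissible $\alpha$ (padded with zeros)
for which this coefficient is divisible by $p$ exactly once.
\[
\begin{array}{c|c|c}
\text{case} & \alpha & \binom{q+1}{\alpha}\\[2pt]
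\hline
q=2,\ r\geq 3 & (1,1,1) & 6\\[2pt]
q=p\geq 3 & (2,\,p-1) & p(p+1)/2\\[2pt]
q>p & (q/p,\;q+1-q/p) & \binom{q}{q/p}\cdot\frac{q+1}{q+1-q/p}
\end{array}
\]
The lemma follows.
\end{proof}

Since $k$ is perfect, $R$ is now a $k$-algebra in a unique way.

\begin{lemma}
\label{lem:qbic}
Only monomials of the form $x_ix_j^q$ occur in $f_R$.
\end{lemma}

\begin{proof}
Let $x^\mu$ be any other monomial of degree $q+1$, and let $c_\mu$ be its coefficient in $f_R$.
All exponents $\mu_j$ are less than $q$.
Their $p$-adic expansions express $x^\mu$ as a product of factors $x_j^{p^s}$ with $p^s<q$, each occurring at most $p-1$ times.
Distribute these factors into monomials $x^{\nu_1},\dots,x^{\nu_r}$, and put $\alpha=(|\nu_1|,\dots,|\nu_r|)$.
By Lucas' theorem, the coefficient of $a_1^{\nu_1}\cdots a_r^{\nu_r}$ in $F_\alpha$ is a unit times $c_\mu$.
By \eqref{eq:vanish}, it suffices to find a distribution for which $\alpha$ is not admissible.

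If $q=2$, there are three linear factors, and we take $\alpha=(1,1,1)$.
If $q\geq 3$, let $x^{\nu_1}$ be a factor of degree greater than $1$ if there is one, and a product of two linear factors otherwise.
Let $x^{\nu_2}$ be the product of all remaining factors.
Then $2\leq\alpha_1\leq q-1$, so $\alpha$ is not admissible.
\end{proof}

\section{Proofs of the main theorems}
\label{s:proofs}

\subsection{Proof of Theorem \ref{thm:hol}}

Here $n=(q+1)r\geq 3r+2$ and $n-2r=(q-1)r=m$.
The first paragraph of the theorem follows from Lemma \ref{lem:tangent}, Proposition \ref{prop:Pic} and Corollary \ref{cor:stable}.

The representation defining $T_X=S^\vee\otimes B$ has weight $(q-1)r-m=0$.
So the image of $L$ in this representation is $H=\SL_r\otimes\SL_m$, and the structure group of $T_X$ reduces to $H$.
Every representation of $H$ is a representation of $L$ of weight $0$, and Theorem \ref{thm:Bochner} applies.
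\qed

\subsection{Proof of Theorem \ref{thm:def}}

By Lemmas \ref{lem:p=0} and \ref{lem:qbic}, the ring $R$ is a $k$-algebra,
and $f_R(x)=xCx^*$ for a matrix $C\in\GL_n(R)$ which reduces to the identity.
The map $g\mapsto gg^*$ is \'etale on $\GL_n$, since its differential is $\dot g\mapsto\dot g\,g^*$.
After a change of coordinates which is trivial over $k$, we may therefore assume that $f_R=f$.

By \eqref{eq:expand}, the ideal $I$ then contains all $\beta(a_i,a_j)$.
These elements generate $I$ by flatness and Nakayama's lemma.
So $R[a]/I=A\otimes_kR$, and Proposition \ref{prop:cone} gives $\mathcal X\cong X\otimes_kR$.

For the last statement, note that a noetherian local ring in which $p\neq 0$ has an Artin quotient in which $p\neq 0$.
\qed

\subsection{Proofs of Corollaries \ref{cor:Fano} and \ref{cor:unif}}

Let $q\geq 3$ and $i\geq 1$.
By Lemma \ref{lem:tangent} and Proposition \ref{prop:Pic},
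the variety $X(q,2,2q+2+i)$ is Fano of Picard number one, index $i$ and dimension $4q-4+2i$.
Theorem \ref{thm:def} applies to it. This proves Corollary \ref{cor:Fano}.

For $q\geq 4$, the same two statements show that $X(q,2,8)$
is a simply connected canonically polarized eightfold of Picard number one.
In both cases $T_X=S^\vee\otimes B$ is strongly stable by Corollary \ref{cor:stable}.
The Fano varieties are not homogeneous, because their automorphism groups are finite by \ref{ss:aut} below.
\qed

\subsection{Proof of Theorem \ref{thm:forms} (1)}

By Theorem \ref{thm:hol}, the global $j$-forms are the forms with constant coefficients in the $du_{ab}$
which are invariant under $\SL_r\times\SL_m$.
Invariance under the diagonal torus of $\SL_m$ forces all column indices $b$ to occur equally often in each monomial.
Hence $m\mid j$.

Let $j=m$. The monomials which are invariant under both diagonal tori are
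\[
du_c=du_{c(1),1}\wedge\dots\wedge du_{c(m),m},
\]
where $c\colon\{1,\dots,m\}\to\{1,\dots,r\}$ takes each value $q-1$ times.
The signed permutation matrices in $\SL_m$ permute them transitively up to sign.
So the space of invariants has dimension at most one.

We claim that $\sum_c du_c$ is invariant.
For $y\in k^r$, the form
\[
\bigwedge_{b=1}^m\Bigl(\sum_a y_a\,du_{ab}\Bigr)
\]
is invariant under $\SL_m$.
These forms span a copy of the $\SL_r$-module of symmetric tensors of degree $m$,
which is dual to the space of polynomials of degree $m$ in $y_1,\dots,y_r$.
Under this duality, $\sum_c du_c$ takes a polynomial to its coefficient at $(y_1\cdots y_r)^{q-1}$.
This functional is the projection onto the one-dimensional part of degree $m$ of $k[y]/(y_1^q,\dots,y_r^q)$.
The ideal $(y_1^q,\dots,y_r^q)$ is stable under $\GL_r$, so the functional is invariant under $\SL_r$.
\qed

\subsection{Proof of Theorem \ref{thm:forms} (2)}
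\label{ss:aut}

We show more generally that $\Aut X(q,r,n)=\mathrm{PGU}_n(q)$ whenever $r\geq 2$ and $n\geq 3r+2$.

Every representation of $\PGL_{rm}$ gives a representation of $L$ of weight $0$.
By Theorem \ref{thm:Bochner} and Lemma \ref{lem:intrinsic},
the subgroup $\PGL_r\times\PGL_m\subset\PGL(T_xX)$ is therefore determined by the global tensors on $X$.
So is its unique closed orbit in $\PP(T_xX)$, the Segre variety $\PP(S_x^\vee)\times\PP(B_x)$.
An automorphism $\phi$ of $X$ thus preserves this bundle of Segre varieties.
As $r\neq m$, it preserves both rulings.
Hence $\phi^*S\cong S\otimes\OO(a)$ for some $a$, and comparing determinants gives $a=0$.

It follows that $\phi$ lifts to a $\GL_r$-equivariant automorphism of $Z^\circ$, and so of the graded ring $A$.
Its action on $A_1$ commutes with $\GL_r$, so it is given by an element of $\GL(V)$.
This element preserves the ideal of $Z$, and in particular the line spanned by $f(a_1)$.
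Therefore it preserves $\beta$ up to a scalar, and $\phi$ is induced by an element of $\mathrm{PGU}_n(q)$.

Conversely, $\mathrm{PGU}_n(q)$ acts on $X$.
An isometry which acts trivially on $X$ acts on $S$ by a scalar, since $H^0(X,\End S)=k$ by Theorem \ref{thm:Bochner}.
The fibres of $S$ span $V$, so the isometry is scalar. Hence the action is faithful.
\qed

\end{document}
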